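\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\newcommand\R{\mathbb{R}}\newcommand\Z{\mathbb{Z}}\newcommand\T{\mathbb{T}}
\newcommand\rH{\mathrm{H}}\newcommand\rh{\mathrm{h}}
\newcommand\cC{\mathcal{C}}\newcommand\cF{\mathcal{F}}\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}\newcommand\cR{\mathcal{R}}\newcommand\cS{\mathcal{S}}
\newcommand\me{\mathsf{e}}\newcommand\mf{\mathsf{f}}
\newcommand\mj{\mathsf{j}}\newcommand\ms{\mathsf{s}}
\newcommand\eps{\varepsilon}\newcommand\wh{\widehat}
\newcommand\nt[1]{\|#1\|_{\T}}

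\title{1--D Schr\"odinger operators with $\delta$-interactions on incommensurate lattices:\\ overlapping point and absolutely continuous spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kronig--Penney Hamiltonian $\rH_\theta$ with $\delta$-interactions of strengths $\beta_0$, $\beta_1$, and $\alpha$ on $\Z$, $\Z+\frac12$, and $\theta+\omega\Z$. The number $\omega$ is of Roth type, which includes almost all numbers and all algebraic irrationals.

Let $\alpha\beta_0\neq0$ and $\beta_1/\beta_0>1$. We prove that for $\theta=0$ and for almost every $\theta$ the absolutely continuous spectrum and the closure of the set of eigenvalues intersect in a set of density one on the positive semi-axis. The eigenfunctions decay exponentially. Thus no mobility edge separates the localized and the extended states of this ergodic operator. For two simple Dirac combs ($\beta_1=0$) of arbitrary nonzero strengths, both types of states occur at arbitrarily high energies.

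Near suitable resonances the problem is reduced to a Jacobi matrix whose potential has a corner. We show that such a corner binds the ground state at every coupling.
\end{abstract}

\noindent{\bf Keywords:} Schr\"odinger operator, point interaction, quasi-periodic potential, localization, absolutely continuous spectrum

\noindent{\bf AMS Subject classification:} 34L05, 34L40, 47B36, 81Q10

\tableofcontents

\section{Introduction}

A periodic array of $\delta$-interactions is the standard solvable model of a crystal \cite{AGHH}. If two arrays with incommensurate periods are superposed, the set $X$ of centers is still discrete, but the infimum $d_*$ of the distances between its points is zero. Kostenko and Malamud \cite{KM} related Hamiltonians with $d_*=0$ to Jacobi matrices, and in this way studied their self-adjointness, semiboundedness, and discreteness. They left for later work problem $(d)$ of their list, which asks for the absolutely continuous and singular parts of the spectrum.

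We treat this problem for the operator in $L^2(\R)$ given by
\begin{equation}\label{H}
\rH_\theta=-\frac{d^2}{dx^2}+\sum_{n\in\Z}\Bigl(\beta_0\delta(x-n)+\beta_1\delta(x-n-\tfrac12)+\alpha\delta(x-\theta-n\omega)\Bigr),
\end{equation}
where $\alpha,\beta_0,\beta_1,\theta\in\R$. Throughout, $\omega>0$ is of \emph{Roth type}, that is, for every $\eps>0$
\begin{equation}\label{roth}
\nt{m\omega}:=\operatorname{dist}(m\omega,\Z)\ge c_\eps|m|^{-1-\eps},\qquad m\in\Z\setminus\{0\}.
\end{equation}

Let us recall what is known about related models. For analytic quasi-periodic potentials with Diophantine frequencies, Dinaburg and Sinai \cite{DS} found absolutely continuous spectrum at high energies. Eliasson \cite{El} proved that the spectrum is purely absolutely continuous there, and also at weak coupling. The weak coupling result extends to discrete operators with sufficiently many derivatives \cite{Cai}. Eigenvalues appear at strong coupling \cite{Sin,FSW}. For Kronig--Penney models with modulated strengths or positions, see \cite{BFLT,SJ}, where localized and extended states are separated by mobility edges.

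Coexistence of absolutely continuous spectrum with singular or point spectrum was established by Bourgain \cite{Bo}, Fedotov and Klopp \cite{FK}, Avila \cite{Av}, Zhang \cite{Zh}, and Bjerkl\"ov and Krikorian \cite{BK}. In the one-frequency examples \cite{Av,Zh,BK} the two components are found in different energy intervals. Eigenvalues that are dense in the absolutely continuous spectrum are known for specially constructed decaying potentials \cite{Na,Si97}, which are not ergodic.

Localization at all couplings holds for monotone sampling functions with a jump \cite{JK,JLS}, but a jump destroys all absolutely continuous spectrum \cite{DK}. Small continuous sampling functions with point spectrum at a prescribed phase were constructed in \cite{DG}. On the other hand, when the Fourier coefficients decay like $|m|^{-s}$ with $s>1$, formal perturbation theory predicts delocalization at weak coupling \cite{Mo}.

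Our main result is the following (Theorems \ref{th_ac} and \ref{th_pp}). Here $\sigma_{pp}$ is the closure of the set of eigenvalues, and an eigenvalue is called \emph{localized} if its eigenfunction decays exponentially.

\medskip
\emph{There are a set $\cK\subset\R_+$ with $\lim_{E\to\infty}|\cK\cap[0,E]|/E=1$ and a set $\Omega\subset\R$ of full measure, $0\in\Omega$, such that:}
\begin{description}
\item $(a)$ \emph{For every $\theta$, $\cK\subset\sigma_{ac}(\rH_\theta)$, and the spectrum is purely absolutely continuous on $\cK$.}
\item $(b)$ \emph{If $\alpha\beta_0\ne0$, $\beta_1/\beta_0>1$, and $\theta\in\Omega$, then every point of $\cK$ is a limit of localized eigenvalues. In particular,}
\[
\lim_{E\to\infty}\frac1E\,\bigl|\sigma_{ac}(\rH_\theta)\cap\sigma_{pp}(\rH_\theta)\cap[0,E]\bigr|=1 .
\]
\item $(c)$ \emph{If $\alpha\beta_0\ne0$, $\beta_1/\beta_0<1$, and $\theta\in\Omega$, then for all odd $n>0$ outside a set of density zero there is a localized eigenvalue $E$ with $\sqrt E=\pi n+2\pi/\omega+O(1/n)$.}
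\end{description}

For instance, $(b)$ applies to
\[
-\frac{d^2}{dx^2}+\sum_{n\in\Z}\bigl(\delta(x-n)+2\delta(x-n-\tfrac12)+\delta(x-n\sqrt2)\bigr).
\]
We know of no earlier ergodic Schr\"odinger operator on the line for which the almost sure sets $\sigma_{ac}$ and $\sigma_{pp}$ were shown to intersect in positive measure. By $(c)$, Eliasson's theorem fails for two Dirac combs, however weak they are, and even for the golden mean. Note that the eigenvalues themselves lie outside $\cK$. We do not decide whether $\rH_\theta$ has singular continuous spectrum, or pure point spectrum on some interval.

Let us explain the mechanism. As a center of one lattice passes through a center of the other, the transfer matrix has a corner, so its Fourier coefficients decay like $m^{-2}$. Inside a band the small divisors are roughly $|m|^{-1}$, and the corner is harmless. At a band edge they are roughly $m^{-2}$, and all scales contribute comparably. The main new step is to show that these contributions bind a state if they have the right sign (Theorem \ref{th_ground}):

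\emph{a discrete Schr\"odinger operator with even sampling function $V$, whose Fourier coefficients are summable and satisfy $\wh V(m)\le-b/m^2$ for $m\neq0$, has a square summable ground state at phase zero, for every $b>0$.}

This is a nonperturbative statement. Its proof combines classical tools: Perron--Frobenius positivity in the Aubry dual representation, a ground state identity (cf.\ \cite{FS}), the Denjoy--Koksma inequality, and Riesz products. The passage to almost every phase is a multiscale argument that uses evenness as in \cite{FSW}. The reduction of \eqref{H} to a Jacobi matrix is a version of the KAM scheme of \cite{DS,MP,El} designed for the decay $m^{-2}$. The condition $\beta_1/\beta_0>1$ gives the right sign at a dense set of resonances: the stronger corner at $\frac12$ determines the gap, and the weaker corner at $0$ binds a state at its edge.

The paper is organized as follows. Section \ref{s2} collects standard facts. Section \ref{s3} deals with Jacobi matrices. The reduction is carried out in Section \ref{s4} and applied to $\rH_\theta$ in Section \ref{s5}.

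\textbf{Notation.} $\T=\R/\Z$ and $\wh F(m)=\int_\T F(x)e^{-2\pi imx}dx$. The symbol $|\cdot|$ denotes both Lebesgue measure and the operator norm of a matrix. We put
\[
\me=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
\mf=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
\ms=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \mj=\me-\mf .
\]
$F^\circ$ is the traceless part of $F$, and $\Pi_{>N}F$ is the part of its Fourier series with $|m|>N$. By $\cR$ we denote the Banach algebra of Lipschitz functions on $\T$ whose derivative is a uniform limit of step functions, with the Lipschitz norm. Positive constants $c,C$ may change from line to line.

\section{Preliminaries}\label{s2}

\subsection{Irrational rotations}

Let $q_j$, $j\ge1$, be the denominators of the convergents of $\omega$. Then
\begin{equation}\label{cf}
\frac1{2q_{j+1}}<\nt{q_j\omega}<\frac1{q_{j+1}},\qquad q_{j+2}\ge2q_j,\qquad q_{j+1}\le C_\eps q_j^{1+\eps}.
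\end{equation}
Any $N$ consecutive multiples of $\omega$ are $c_\eps N^{-1-\eps}$-separated and $C_\eps N^{-1+\eps}$-dense in $\T$. The separation implies, for all $y\in\R$ and $d>0$,
\begin{equation}\label{sum}
\sum_{|m|\le2N,\ \nt{y+m\omega}\ge d}\nt{y+m\omega}^{-1}\le C(d^{-1}+N^{5/4}).
\end{equation}
The Denjoy--Koksma inequality \cite{He79} states that for $r$ of bounded variation on $\T$
\begin{equation}\label{DK}
\Bigl|\frac1{q_j}\sum_{m=1}^{q_j}r(\xi+m\omega)-\int_\T r\Bigr|\le\frac{\Var r}{q_j}.
\end{equation}

Parameters will be selected by the following elementary fact. If a continuous function on an interval takes a value $\ge a$ and a value $\le-a$, then it maps some compact subinterval onto $[-a,a]$.

\subsection{Bounded solutions}

The potential in \eqref{H} is a translation bounded measure, so the quadratic form on $W^{1,2}(\R)$ defines a self-adjoint operator $\rH_\theta$. Solutions of $\rH_\theta u=Eu$ are continuous, and $u'$ jumps at a center by $u$ times the strength. Strengths are added if centers coincide. Let $T_E(x,y)$ be the transfer matrix for $(u,u')$. The next lemma is standard (cf.\ \cite{CS}); we recall the proof from \cite{Si96}.

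\begin{lemma}\label{l_bdd}
Let $\sup_{x,y}|T_E(x,y)|<\infty$ for every $E$ in a Borel set $\cK$. Then on $\cK$ the spectral measure of $\rH_\theta$ is equivalent to Lebesgue measure.
\end{lemma}
\begin{proof}
Gronwall's inequality gives $|T_{E+i\eps}(x,y)|\le Ce^{C\eps|x-y|}$. Let $m_\pm$ and $u_\pm$ be the Weyl functions and Weyl solutions at $E+i\eps$, $0<\eps<1$, based at a point which is not a center. Since $\|u_\pm'\|\le C\|u_\pm\|$, we get $\im m_\pm=\eps\|u_\pm\|^2\ge c(1+|m_\pm|^2)$. So the imaginary part of the trace of the Weyl matrix stays between two positive constants as $\eps\downarrow0$.
\end{proof}

\subsection{Cocycles}

A continuous map $A:\T\to SL(2,\R)$, called a cocycle, defines the recursion $Z(x+\frac\omega2)=A(x)Z(x-\frac\omega2)$. A continuous $B:\R\to SL(2,\R)$ with $B(x+1)=\pm B(x)$ \emph{conjugates} $A$ to $B(x+\frac\omega2)^{-1}A(x)B(x-\frac\omega2)$.

Put $F^\sharp(x)=\ms F(-x)\ms$. We call $A$ \emph{reversible} if $A^\sharp=A^{-1}$. Conjugations with $B^\sharp=B$ preserve this property. If $Q$ is a constant reversible matrix, then a cocycle $Q(I+F)Q$ is reversible precisely when $F_{12}$, $F_{21}$, $\tr F$ are even and $F_{11}-F_{22}$ is odd.

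A cocycle homotopic to a constant has a rotation number in $\R/2\pi\Z$, the mean angle by which it turns vectors \cite{He83}. This number equals $\rho$ for $e^{\rho\mj}$ and is invariant under conjugations uniformly close to $I$.

\section{Jacobi matrices whose potential has a corner}\label{s3}

In this section
\begin{equation}\label{V}
V(x)=\wh V(0)-\sum_{m\ne0}v_me^{2\pi imx},\qquad v_m=v_{-m}\ge\frac b{m^2},\qquad\sum_{m\neq0} v_m\le\frac1b,
\end{equation}
with some $b>0$, and $\rh_x$ acts in $l_2(\Z)$ by
\[
(\rh_xu)(n)=2u(n)-u(n+1)-u(n-1)+V(x+n\omega)u(n).
\]
The number $E_0=\inf\sigma(\rh_x)$ does not depend on $x$.

\subsection{The ground state}

\begin{theorem}\label{th_ground}
Assume \eqref{V}. With constants depending only on $\omega$ and $b$, the following hold for all $x\in\T$ and $0<\delta<1$.

$(i)$ If $f(n)=0$ whenever $\nt{x+n\omega}<\delta$, then $((\rh_x-E_0)f,f)\ge c\delta\|f\|^2$.

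$(ii)$ Let $E\le E_0+c\delta/2$, with $c$ from $(i)$. If $\nt{x+n\omega}\ge\delta$ and $(\rh_xu)(n)=Eu(n)$ for $n_-<n<n_+$, then for $n_-\le n\le n_+$
\[
|u(n)|\le\frac C\delta\bigl(e^{-\gamma(n-n_-)}|u(n_-)|+e^{-\gamma(n_+-n)}|u(n_+)|\bigr),\qquad\gamma=c'\sqrt\delta .
\]

$(iii)$ There is a real $\psi$ with $\rh_0\psi=E_0\psi$, $\psi(0)=1$, and $|\psi(n)|\le Ce^{-|n|^{1/3}}$.
\end{theorem}

We need some preparation. Write $g_\eta=g(\cdot+\eta)$. The transform $u\mapsto\sum u(n)e^{2\pi in\xi}$ takes $\rh_x$ to the operator
\[
\wh\rh_xg=Dg-\sum_mv_me^{2\pi imx}g_{m\omega},\qquad D(\xi)=2-2\cos2\pi\xi+\wh V(0),
\]
in $L^2(\T)$. Fix $E\in(E_0-1,E_0)$ and define a function $\varphi$ and a number $a>0$ by
\begin{equation}\label{phi}
(\wh\rh_0-E)\varphi=a,\qquad\int\varphi=1;\qquad M:=\int\varphi^2\ge1 .
\end{equation}
The function $\varphi$ is real, even, and analytic, being a multiple of the transform of the Green function at the origin. The semigroup $e^{-t\wh\rh_0}$ preserves positivity, so $\varphi\ge0$. Then \eqref{phi} gives $\varphi>0$. Expanding the square and using \eqref{phi}, we obtain
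\begin{equation}\label{gsr}
((\wh\rh_x-E)\varphi g,\varphi g)=a\int\varphi|g|^2+\frac12\sum_mv_m\int\varphi\varphi_{m\omega}\,|g-e^{2\pi imx}g_{m\omega}|^2 .
\end{equation}
Take $x=0$ and $g=\varphi_\eta/\varphi$. Translations commute with the nonlocal part of $\wh\rh_0$, and $\varphi$ is even. Hence the left side equals $a+2(1-\cos2\pi\eta)\int\varphi^2\cos2\pi\xi$. Also $\int\varphi_\eta^2/\varphi\ge1$ by the Schwarz inequality. Therefore
\begin{equation}\label{rule}
\sum_mv_m\int\varphi\varphi_{m\omega}\Bigl(\frac{\varphi_\eta}\varphi-\frac{\varphi_{\eta+m\omega}}{\varphi_{m\omega}}\Bigr)^2\le8\pi^2\eta^2M,\qquad\eta\in\R .
\end{equation}
We draw two consequences of \eqref{rule}, which are incompatible if $M$ is large. Put $\Phi_q=q^{-1}\sum_{m=1}^q\varphi_{m\omega}$ and $r_q=\varphi/\Phi_q$.

\begin{lemma}\label{l_top}
For every $\eps>0$ there is $q\le C_\eps M^{1+\eps}$ such that $\frac12\le\Phi_q\le2$ and $\Var r_q\le C_\eps M^{1+\eps}$.
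\end{lemma}
\begin{proof}
Keep the terms $1\le m\le q$ in \eqref{rule}, divide by $\eta^2$, and let $\eta\to0$. With $g=\varphi'/\varphi$, Jensen's inequality gives
\[
8\pi^2M\ge\frac b{q^2}\sum_{m=1}^q\int\varphi\varphi_{m\omega}(g-g_{m\omega})^2\ge\frac bq\int\varphi\Phi_q\Bigl(g-\frac{\Phi_q'}{\Phi_q}\Bigr)^2=\frac bq\int\varphi\Phi_q\Bigl(\frac{r_q'}{r_q}\Bigr)^2 .
\]
By the Schwarz inequality, $(\Var r_q)^2\le CMq\int\varphi\Phi_q^{-3}$. Thus
\begin{equation}\label{var}
\Var r_q\le C\sqrt{Mq}\qquad\text{if}\quad\Phi_q\ge\tfrac12 .
\end{equation}

Let $\varrho_j=\max\Phi_{q_j}/\min\Phi_{q_j}$. Then $\varrho_j\to1$ by \eqref{DK}. Suppose that $\varrho_{j+1}\le2$. Since $\int\Phi_{q_{j+1}}=1$, we have $\frac12\le\Phi_{q_{j+1}}\le2$ and $\int r_{q_{j+1}}\ge\frac12$. Substitute $\varphi=r_{q_{j+1}}\Phi_{q_{j+1}}$ into $\Phi_{q_j}$ and apply \eqref{DK} to $r_{q_{j+1}}$. This yields
\[
\varrho_j\le\varrho_{j+1}\frac{1+\delta_j}{1-\delta_j},\qquad\delta_j:=\frac{C\sqrt{Mq_{j+1}}}{q_j}\le C_\eps\sqrt M\,q_j^{-(1-\eps)/2},
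\]
provided $\delta_j<1$. By \eqref{cf}, $\sum_{i\ge j}\delta_i\le\frac18$ as soon as $q_j\ge C_\eps M^{1/(1-\eps)}$. Downward induction from a very large index gives $\varrho_j\le2$ for all such $j$. Take the least of them, use \eqref{cf} and \eqref{var}, and rename $\eps$.
\end{proof}

\begin{lemma}\label{l_bottom}
Let $c_0=(2+8\pi^2/b)^{-1}$. There are $\eta_1,\dots,\eta_p\in[\frac1M,\frac14]$ such that $\eta_{i+1}\le\eta_i/4$, $p\ge c\log M-C$, and $\int\varphi\varphi_{\eta_i}\ge c_0M$.
\end{lemma}
\begin{proof}
Suppose that $\eta>0$, $\eta\equiv-m\omega\pmod1$, and $0<|m|\le1/\eta$. Then $v_m\ge b\eta^2$. Keeping only this term in \eqref{rule} and expanding the square, we get
\[
\int\frac{\varphi^3}{\varphi_{-\eta}}\le\frac{8\pi^2}bM+2\int\varphi\varphi_\eta\le\frac M{c_0}.
\]
Since $M^2\le\int\varphi^3/\varphi_{-\eta}\cdot\int\varphi\varphi_{-\eta}$, it follows that $\int\varphi\varphi_\eta\ge c_0M$.

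By \eqref{cf}, this applies to $\eta=2^i\nt{q_j\omega}$ whenever $1\le4^i\le q_{j+1}/q_j$. For fixed $j$ there are at least $\frac12\log_2(q_{j+1}/q_j)$ such numbers, and they lie between $1/(2q_{j+1})$ and $1/q_j$. An interval $[y,2y)$ contains at most five of all these numbers, because $q_{j+2}\ge2q_j$. Sum over $j$ with $2q_{j+1}\le M$. The largest such $q_{j+1}$ exceeds $\sqrt M$ for large $M$. Hence our numbers meet at least $c\log M-C$ dyadic intervals in $[\frac1M,\frac14]$. It remains to use every third of these intervals.
\end{proof}

\begin{proposition}\label{p_harnack}
$c\le\varphi\le C$, with constants independent of $E$.
\end{proposition}
\begin{proof}
Let $\mathbb E$ be the average with respect to the probability $|\wh\varphi(n)|^2/M$ on $\Z$. Then $\mathbb E\cos2\pi ny=M^{-1}\int\varphi\varphi_y>0$. Consider the Riesz product
\[
P(n)=\prod_{i=1}^p\Bigl(1+\frac{c_0}2\cos2\pi n\eta_i\Bigr).
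\]
Since $\log(1+t)\ge t-t^2$ for $|t|\le\frac12$, Lemma \ref{l_bottom} gives $\mathbb E\log P\ge pc_0^2/4$. The frequencies of $P$ form the set $S=\{\sum\epsilon_i\eta_i:\epsilon_i\in\{0,\pm1\}\}$. These $3^p$ points are $(3M)^{-1}$-separated in $\T$, and the coefficients of $P$ lie in $[0,1]$. With $q$ from Lemma \ref{l_top},
\[
\sum_{y\in S}\varphi(\xi+y)\le2\sum_{y\in S}r_q(\xi+y)\le2\Bigl(3M\int r_q+\Var r_q\Bigr)\le C_\eps M^{1+\eps}.
\]
Consequently,
\[
e^{pc_0^2/4}\le\mathbb EP\le\frac1M\sum_{y\in S}\int\varphi\varphi_y\le C_\eps M^\eps .
\]
As $p\ge c\log M-C$, a small $\eps$ gives $M\le C$, and hence $q\le C$. Now $\varphi\le q\max\Phi_q\le2q$. Moreover, $(D-E)\varphi\ge b\Phi_q/q\ge b/(2q)$ by \eqref{phi}, while $D-E\le5+1/b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_ground}]
$(i)$ Let $\Psi$ be the operator in $l_2(\Z)$ that corresponds to multiplication by $\varphi$, so that $c\le\Psi\le C$. Write $f=\Psi g$. By \eqref{gsr}, Proposition \ref{p_harnack}, and Parseval's identity,
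\begin{align*}
((\rh_x-E)f,f)&\ge c\sum_n|g(n)|^2\sum_mv_m\bigl(1-\cos2\pi m(x+n\omega)\bigr)\\
&\ge c\sum_n\nt{x+n\omega}|g(n)|^2 .
\end{align*}
Here we used $\sum_{m\ge1}m^{-2}(1-\cos2\pi my)=\pi^2y(1-y)$ for $y\in[0,1]$. Let $g_0$ be the restriction of $g$ to $\{n:\nt{x+n\omega}<\delta\}$, and let $g_1=g-g_0$. Then $0=(f,g_0)=(\Psi g_0,g_0)+(\Psi g_1,g_0)$. Hence $\|g_0\|\le C\|g_1\|$ and $\|f\|\le C\|g_1\|$. Letting $E\uparrow E_0$ proves $(i)$.

$(ii)$ By $(i)$, the Dirichlet restriction of $\rh_x-E$ to $(n_-,n_+)$ is at least $c\delta/2$. Conjugation by $e^{\pm\gamma n}$ changes its real part by at most $2(\cosh\gamma-1)\le c\delta/4$. So its Green function is bounded by $C\delta^{-1}e^{-\gamma|n-n'|}$. This is the Combes--Thomas argument.

$(iii)$ By \eqref{gsr}, $E_0-E\ge a/\max\varphi$, so $a\to0$ as $E\uparrow E_0$. A weak limit point of $\varphi$ gives $\psi$ with $\rh_0\psi=E_0\psi$, $\psi(0)=1$, and $\|\psi\|\le C$. The decay follows from $(ii)$ on the interval between $0$ and $2n$, with $\delta=c|n|^{-9/8}$.
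\end{proof}

\subsection{Eigenvalues for almost every phase}

In our application the energy enters the potential nonlinearly. We therefore work with a family of potentials at zero energy.

\begin{theorem}\label{th_msa}
Let $t\mapsto V_t\in\cR$ be continuous on a compact interval $T$, and let all $V_t$ satisfy \eqref{V} with the same $b$. Assume that $E_0(t)$ takes both signs. Then for $\theta=0$ and for almost every $\theta$ there is $t\in T$ such that the equation $\rh_\theta u=0$ with potential $V_t$ has a nonzero exponentially decaying solution.
\end{theorem}
\begin{proof}
We often suppress $t$. Constants are uniform in $t$, and $o(1)$ refers to a parameter $\delta\to0$.

\textbf{1.} \emph{The slope.} Put $d_t=\sum_nV_t'(n\omega+0)\psi(n)^2$. Then $((\rh_x-E_0)\psi,\psi)=d_tx+o(x)$ as $x\downarrow0$. If $\nt{x+n\omega}<x$, then $|n|\ge cx^{-8/9}$. Replacing $\psi$ by zero at these $n$ changes it by $o(x)$. Hence $d_t\ge c$ by Theorem \ref{th_ground}$(i)$.

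\textbf{2.} \emph{Phases and scales.} Put $\delta_0=\delta$ and $\delta_{j+1}=\delta_j^4$. Choose $c_1$ with $\nt{n\omega}\ge2c_1|n|^{-3}$ for $n\neq0$, and let
\[
\Theta=\{\theta\in[0,\delta_2]:\nt{2\theta+n\omega}\ge c_1|n|^{-3}\ \text{for all}\ n\ne0\}\ni0 .
\]
The condition can fail only if $\nt{n\omega}\le4\delta_2$, which forces $|n|\ge c\delta_2^{-8/9}$. So $|\Theta|\ge\delta_2-C\delta_2^{16/9}>0$. The conclusion is invariant under $\theta\mapsto\theta+\omega$. By ergodicity it suffices to treat a fixed $\theta\in\Theta$.

Let $\cC_j=\{x:|\nt x-\theta|<\delta_j\}$ and $\cC_{-1}=\T$. Two visits of an orbit $x+n\omega$ to $\cC_j$ are at least $L_j$ steps apart, where $L_0=c\delta^{-8/9}$ and $L_j=c\delta_j^{-1/3}$ for $j\ge1$. Take $K_0=C/\delta$ and $\gamma_0=c'\sqrt\delta$ from Theorem \ref{th_ground}$(ii)$, and put
\[
K_{j+1}=(1+4\delta_{j+1})K_j,\qquad e^{-(\gamma_j-\gamma_{j+1})L_j}=\delta_{j+1}^4 .
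\]
For small $\delta$ we have $K_j\le K:=2K_0$ and $\gamma_j\ge\gamma:=\gamma_0/2$. We construct nested compact intervals $T_j$ such that the following holds for $t\in T_j$ and all $x$.

\smallskip
$(P_j)$ \emph{If $x+n_\pm\omega\in\cC_{j-1}$, and if $x+n\omega\notin\cC_j$ and $(\rh_xu)(n)=0$ for $n_-<n<n_+$, then on $[n_-,n_+]$}
\[
|u(n)|\le K_j\bigl(e^{-\gamma_j(n-n_-)}|u(n_-)|+e^{-\gamma_j(n_+-n)}|u(n_+)|\bigr).
\]

In particular, these Dirichlet problems are uniquely solvable. Choose $T_0=T_1$ with $E_0(T_1)=[-\delta_1^2,\delta_1^2]$. Then $(P_0)$ follows from Theorem \ref{th_ground}$(ii)$.

Assume $(P_j)$. For $x\in\cC_j$, let $n_-<0<n_+$ be the neighboring visits to $\cC_j$. Let $\widetilde f$ equal $1$ at $0$, vanish outside $(n_-,n_+)$, and solve $\rh_x\widetilde f=0$ at the other points of this interval. Put $\widetilde s_j(x)=(\rh_x\widetilde f)(0)=(\rh_x\widetilde f,\widetilde f)$. This is an even function of $x$. We shall choose $T_{j+1}$ so that
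\begin{equation}\label{nonres}
|\widetilde s_j(x)|\ge\delta_{j+1}^2,\qquad x\in\cC_j\setminus\cC_{j+1},\quad t\in T_{j+1}.
\end{equation}
For $j=0$ this follows from Theorem \ref{th_ground}$(i)$, since $\nt{x+n\omega}\ge\delta_1$ on the support of $\widetilde f$.

\textbf{3.} \emph{Proof of \eqref{nonres} for $j\ge1$.} Choose $1\le l_j\le2/\delta_{j-1}$ with $\nt{l_j\omega}\le\delta_{j-1}/2$. Then $c\delta_{j-1}^{-8/9}\le l_j<L_j$, and $x\pm l_j\omega\in\cC_{j-1}$ for $x\in\cC_j$. Define $f_{j,x}$ and $s_j(x)$ in the same way as $\widetilde f$ and $\widetilde s_j(x)$, but with endpoints $\pm l_j$. They are continuous in $t$, and $|f_{j,x}(n)|\le Ke^{-\gamma|n|}$. Applying $(P_j)$ to $\widetilde f-f_{j,x}$ on $[0,l_j]$ and $[-l_j,0]$, we get
\begin{equation}\label{tiny}
|\widetilde s_j(x)-s_j(x)|\le2K^2e^{-\gamma l_j}\le\delta_{j+2}.
\end{equation}
Likewise, $|s_j(\theta)-s_{j-1}(\theta)|\le\delta_{j+1}$ for $j\ge2$.

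Let $x\in\cC_j\cap[0,\frac12]$, so that $x\le2\delta_1$. Put $l=\lfloor\delta^{-3/4}\rfloor<\min(l_j,L_0)$. The function $u=f_{j,x}-\psi$ vanishes at $0$, and its norm on $|n|\ge l$ is smaller than any power of $\delta$. On $0<|n|<l$ we have $\rh_xu=-\rh_x\psi$, which is $O(\delta_1)$ in norm, and the Dirichlet restriction of $\rh_x$ is at least $c\delta$. Hence $\|f_{j,x}-\psi\|=O(\delta^3)$. By symmetry of $\rh_x$ and $\rh_\theta$,
\begin{align}
s_j(x)-s_j(\theta)&=\sum_n\bigl(V(x+n\omega)-V(\theta+n\omega)\bigr)f_{j,x}(n)f_{j,\theta}(n)\notag\\
&=(d_t+o(1))(x-\theta).\label{slope}
\end{align}
The error is uniform in $j$ and $t$, because $\{V_t\}$ is compact in $\cR$ and $\psi$ decays uniformly.

Next, $s_j(\theta)$ takes on $T_j$ a value $\ge\delta_j^2/4$ and a value $\le-\delta_j^2/4$. For $j=1$ this follows from $(\rh_\theta f_{1,\theta},\psi)=(f_{1,\theta},\rh_\theta\psi)$, which gives $s_1(\theta)=E_0(t)(f_{1,\theta},\psi)+O(\delta_2)$. For $j\ge2$ it follows by comparison with $s_{j-1}(\theta)$, in view of the choice we now make. Choose $T_{j+1}\subset T_j$ which $t\mapsto s_j(\theta)$ maps onto $[-\delta_{j+1}^2,\delta_{j+1}^2]$. Then \eqref{tiny} and \eqref{slope} imply \eqref{nonres}.

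\textbf{4.} \emph{Proof of $(P_{j+1})$.} Let $n_-=n_0<\dots<n_r=n_+$ be the visits to $\cC_j$. For $0<i<r$, express $u(n_i\pm1)$ through $u(n_i)$ and $u(n_{i\pm1})$. The equation at $n_i$, together with $(P_j)$ and \eqref{nonres}, gives
\begin{align*}
|u(n_i)|&\le\frac{2K}{\delta_{j+1}^2}\sum_\pm e^{-\gamma_j|n_{i\pm1}-n_i|}|u(n_{i\pm1})|\\
&\le\delta_{j+1}\sum_\pm e^{-\gamma_{j+1}|n_{i\pm1}-n_i|}|u(n_{i\pm1})| .
\end{align*}
Put $w(n)=e^{-\gamma_{j+1}(n-n_-)}|u(n_-)|+e^{-\gamma_{j+1}(n_+-n)}|u(n_+)|+\epsilon$ with $\epsilon>0$. It satisfies $e^{-\gamma_{j+1}|n-n'|}w(n')\le w(n)$. So $z=\max_{0<i<r}|u(n_i)|/w(n_i)$ obeys $z\le2\delta_{j+1}\max(z,1)$, whence $z\le2\delta_{j+1}$. Applying $(P_j)$ between consecutive visits yields $|u|\le K_j(1+4\delta_{j+1})w$. Let $\epsilon\to0$.

Finally, take $t\in\bigcap T_j$. Since $s_j(\theta)\to0$, a pointwise limit point of $f_{j,\theta}$ is the required solution.
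\end{proof}

\begin{example}
The function $V=\lambda|\sin\pi x|$ has $v_m=2\lambda/(\pi(4m^2-1))$. Apply Theorem \ref{th_msa} to $V-t$. For every $\lambda>0$ and almost every $\theta$, the operator $\rh_\theta$ has localized eigenvalues in every neighborhood of $E_0$.
\end{example}

\section{Reduction of the operator $\rH_\theta$ to a Jacobi matrix}\label{s4}

Fix $\vartheta\in(0,1)$ and let $R$ be large. We take $E=k^2$ with $R/2\le k\le3R$ and $|\sin k|\ge\vartheta/2$. Constants may depend on $\alpha,\beta_0,\beta_1,\omega,\vartheta$. The symbol $o(1)$ refers to $R\to\infty$ and is uniform in the other variables.

\subsection{Transfer matrices}

First let $\alpha=0$, and let $\Phi(x)$ be the transfer matrix of $U=(u,u'/k)$ from $0$ to $x$. At a center we use the mean of the one-sided derivatives. Then $\Phi^\sharp=\Phi$. For $|x|\le1$, the difference $\Phi(x)-e^{kx\mj}$ and its $k$-derivative are $O(1/R)$. Since $\Phi(1)^{-1}=\Phi(-1)=\ms\Phi(1)\ms$, the diagonal entries of $\Phi(1)$ are equal. Thus $\Phi(1)=De^{\kappa\mj}D^{-1}$ with a diagonal $D\in SL(2,\R)$, and
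\[
D=I+O(1/R),\qquad\kappa=k+O(1/R),\qquad\partial_k\kappa=1+O(1/R).
\]
The matrix $P(x)=\Phi(x)De^{-\kappa x\mj}=I+O(1/R)$ is $1$-periodic, $P^\sharp=P$, and $\partial_kP=O(1)$. Its first row $(p_1,p_2)$ is continuous, $p_1$ is even, and $p_2$ is odd. In particular, $p_2(0)=p_2(\frac12)=0$.

Now let $\alpha$ be arbitrary and put $Z=P^{-1}U$. Between the points of $\theta+\omega\Z$ we have $Z'=\kappa\mj Z$. At these points $Z$ is multiplied by $I+\frac\alpha kP^{-1}\mf P$. Hence the equation $\rH_\theta u=k^2u$ is equivalent to the recursion along $\theta+\omega\Z$ for the reversible cocycle
\begin{equation}\label{A}
A_k=e^{\kappa\omega\mj/2}(I+\cF)e^{\kappa\omega\mj/2},\qquad
\cF=\frac\alpha k\begin{pmatrix}-p_1p_2&-p_2^2\\p_1^2&p_1p_2\end{pmatrix}.
\end{equation}

Off $\frac12\Z$ we have $P'=k\mj P-\kappa P\mj=O(1)$. Therefore $P^{(r)}=O(R^{r-1})$ and $\cF^{(r)}=O(R^{r-2})$ for $r=1,2,3$. At $x=l/2$, $l\in\{0,1\}$, the derivative $\cF'$ jumps by $4\pi^2\lambda_l\mf$, where
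\[
\lambda_l=\frac{\alpha\beta_l\,p_1(l/2)^2}{2\pi^2k}=\frac{\alpha\beta_l}{2\pi^2k}(1+o(1)).
\]
Integration by parts gives $\wh\cF(m)=O(m^{-2})$ and
\begin{equation}\label{asym}
\wh\cF(m)=-\frac{\lambda_0+(-1)^m\lambda_1}{m^2}\,\mf+O\Bigl(\frac R{|m|^3}\Bigr).
\end{equation}

\subsection{The conjugation step}

Introduce the weight, norms, and scales
\[
W(r)=\frac1{r^2}\Bigl(\frac1R+\frac R{R+r}\Bigr),\qquad\|F\|_N=\sup_m\frac{|\wh F(m)|}{W(\max(N,|m|))},\qquad N_j=2^j\sqrt R .
\]
The estimates above and $\cF=O(1/R)$ give $\|\cF\|_{N_0}\le C_0$. The function $r^2W(r)\le2$ is decreasing, and $W(2r)\ge W(r)/8$. It follows that
\begin{equation}\label{alg}
\|F\|_\infty\le CNW(N)\|F\|_N,\qquad\|FG\|_N\le CNW(N)\|F\|_N\|G\|_N ,
\end{equation}
and, for a trigonometric polynomial $Y$ of degree at most $2N$,
\begin{equation}\label{mult}
\|YF\|_N+\|FY\|_N\le C\|F\|_N\sum_m|\wh Y(m)| .
\end{equation}
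If $\det(I+F)=1$, then $\tr F=-\det F$, and so
\begin{equation}\label{trace}
\|\tr F\|_N\le CN^{-1}\|F\|_N^2 .
\end{equation}

Let $Q\in SL(2,\R)$ be constant and reversible, with $|Q|\le2$. For traceless $Y$ put
\[
Y_+(x)=Q^{-1}Y(x+\tfrac\omega2)Q,\qquad Y_-(x)=QY(x-\tfrac\omega2)Q^{-1},\qquad\cL Y=Y_+-Y_- .
\]
The operator $\cL$ acts on each Fourier mode separately, and $\cL(Y^\sharp)=-(\cL Y)^\sharp$. Below we solve $\cL Y=Z$ only for real $Z$ with $Z^\sharp=-Z$. The solutions are real and satisfy $Y^\sharp=Y$, so all cocycles remain reversible.

\begin{lemma}\label{l_step}
The map $e^Y$ conjugates $Q(I+F)Q$ to $Q(I+\widetilde F)Q$, where
\[
\|\widetilde F-F+\cL Y\|\le Cy\,(\|F\|+\|\cL Y\|)
\]
in any Banach space norm in which left and right multiplications by $Y_\pm$ have norm at most $y\le1$.
\end{lemma}
\begin{proof}
This follows from $\widetilde F=e^{-Y_+}Fe^{Y_-}-\int_0^1e^{-tY_+}(\cL Y)e^{tY_-}dt$.
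\end{proof}

\subsection{Nonresonant scales}

Call $\rho$ \emph{admissible up to} $L\le\infty$ if $R<\rho/\omega<2R$, $|\sin(\rho/\omega)|>\vartheta$, and
\begin{equation}\label{dio}
\nt{\rho/\pi+m\omega}\ge\max(N_0,|m|)^{-5/4},\qquad|m|<L .
\end{equation}
Put $\Lambda=2C_0+2$ and $I(\rho)=\{k:|\omega k-\rho|\le\Lambda'/R\}$, where $\Lambda'$ is a large constant depending on $\Lambda$.

\begin{lemma}\label{l_kam}
Let $R$ be large, let $\rho$ be admissible up to $L$, and put $Q=e^{\rho\mj/2}$ and $\cS_{-1}(\rho)=I(\rho)$. For $j\ge0$ with $N_j<L$ and $k\in\cS_{j-1}(\rho)$, a smooth map $B_j=I+o(1)$ conjugates $A_k$ to a reversible cocycle $Q(I+F_j)Q$ that depends continuously on $(\rho,k)$. Define
\[
\tau_j=\tfrac12\bigl(\wh F_j(0)_{12}-\wh F_j(0)_{21}\bigr),\qquad\cS_j(\rho)=\{k\in\cS_{j-1}(\rho):|\tau_j|\le\Lambda W(N_j)\}.
\]
Then:

$(i)$ $\tau_j$ maps some interval $I_j\subset\cS_j(\rho)$ onto $[-\Lambda W(N_j),\Lambda W(N_j)]$.

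$(ii)$ On $\cS_j(\rho)$ we have $\|F_j\|_{N_j}\le C$, and $\wh F_j(m)=\wh\cF(m)+o(1)W(|m|)$ for $|m|>N_j$.

$(iii)$ If $L=\infty$ and $k\in\bigcap_j\cS_j(\rho)$, then a continuous $B=I+o(1)$ conjugates $A_k$ to $e^{\rho\mj}$.
\end{lemma}
\begin{proof}
Take $B_0=I$. By \eqref{A}, $F_0=\cF+(\kappa\omega-\rho)\mj+o(1)$ in $\|\cdot\|_{N_0}$. This proves $(i)$ and $(ii)$ for $j=0$ if $\Lambda'$ is large.

Let $k\in\cS_j(\rho)$ and $N_{j+1}<L$. On the $m$-th mode, $\cL$ is normal with eigenvalues $2i\sin\pi m\omega$ (on $\mj$) and $2i\sin(\pi m\omega\pm\rho)$. Hence we can solve
\[
\cL Y=F_j^\circ-\Pi_{>N_{j+1}}F_j^\circ-\tau_j\mj ,
\]
taking $\wh Y(0)$ orthogonal to $\mj$. By \eqref{sum} and \eqref{dio},
\[
\sum_m|\wh Y(m)|\le CN_j^{5/4}W(N_j)\le CN_j^{-3/4}.
\]
Put $B_{j+1}=B_je^Y$. Lemma \ref{l_step}, \eqref{mult}, and \eqref{trace} give
\begin{equation}\label{rec}
F_{j+1}=\tau_j\mj+\Pi_{>N_{j+1}}F_j+O(N_j^{-3/4})\quad\text{in}\quad\|\cdot\|_{N_{j+1}} .
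\end{equation}
Thus $\tau_{j+1}=\tau_j+O(N_j^{-3/4})W(N_{j+1})$. Since $W(N_{j+1})\le W(N_j)/4$, the interval $I_{j+1}\subset I_j$ exists. On $\cS_{j+1}(\rho)$,
\[
\|F_{j+1}\|_{N_{j+1}}\le\max(\Lambda,\|F_j\|_{N_j})+CN_j^{-3/4}.
\]
As $\sum_jN_j^{-3/4}=o(1)$, the norms never exceed $\max(\Lambda,\|F_0\|_{N_0})+1$, and the constants are uniform in $j$. Summing the errors in \eqref{rec} proves $(ii)$. In $(iii)$, the maps $B_j$ converge uniformly, and $\|F_j\|_\infty\to0$ by \eqref{alg}.
\end{proof}

\subsection{The normal form at a resonance}

Put $Q_\mu=I+\frac\mu2\me$ and $z=p_1+ip_2$. For $n>0$ define
\begin{align}
\Gamma_n&=\int_\T\bigl((\cF_{12}+\cF_{21})\cos2\pi nx+(\cF_{11}-\cF_{22})\sin2\pi nx\bigr)dx\notag\\
&=\frac\alpha k\re\int_\T z^2e^{2\pi inx}dx .\label{Gamma}
\end{align}

\begin{proposition}\label{p_nf}
Let $\alpha\beta_0\ne0$ and $c_2>0$, and let $R$ be large. Let $n\ge R/4$ be odd, and let $\rho\in\pi n\omega+2\pi\Z$ be admissible up to $n$. Suppose that
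\begin{equation}\label{sign}
\lambda_0\Gamma_n>0,\qquad|\Gamma_n|\ge c_2W(n),\qquad k\in I(\rho).
\end{equation}
Define $j$ by $N_j<n\le2N_j$. Then there are an interval $T\subset\cS_j(\rho)$ and a family $V_k$, $k\in T$, satisfying the assumptions of Theorem \ref{th_msa}, such that $A_k$ is conjugate to $Q_\mu(I+\mu^{-1}V_k\mf)Q_\mu$ with some $\mu=\mu(k)\ne0$.
\end{proposition}
\begin{proof}
We choose a small $\eps$, then a large $K$, and finally $R$. Constants without subscripts do not depend on $\eps$ or $K$.

\textbf{1.} \emph{Removing the rotation.} The map $e^{\pi nx\mj}$ conjugates $Q(I+F_j)Q$ to $I+G_j$, where $G_j=e^{-\pi nx\mj}F_je^{\pi nx\mj}$. By \eqref{mult}, $\|G_j\|_{N_j}\le C$. Multiplying the matrices and using Lemma \ref{l_kam}$(ii)$, we find
\begin{equation}\label{zero}
\wh G_j(0)_{12}-\wh G_j(0)_{21}=2\tau_j,\qquad\wh G_j(0)_{12}+\wh G_j(0)_{21}=\Gamma_n+o(W(n)).
\end{equation}
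Since $|\Gamma_n|\le4C_0W(n)$, the function $\nu_j=\wh G_j(0)_{21}$ maps a subinterval $T_j\subset I_j$ onto $[-W(N_j),W(N_j)]$.

Let $N=N_J$ be the scale in $[Kn^2,2Kn^2)$. For $|m|\ge N$ we have $W(|m|)\asymp|\lambda_0|/m^2$ and $R/|m|^3\le CW(|m|)/K$. The lower left entry of $e^{-\pi nx\mj}\mf e^{\pi nx\mj}$ is $\frac12+\frac12\cos2\pi nx$. As $n$ is odd, the terms with $\lambda_1$ in \eqref{asym} cancel to leading order. We obtain
\begin{equation}\label{high}
\wh G_j(m)_{21}=-\lambda_0m^{-2}+\bigl(O(1/K)+o(1)\bigr)W(|m|),\qquad|m|>N .
\end{equation}

\textbf{2.} \emph{Scales between $n$ and $N$.} Starting from $\mu_j=0$, we construct conjugate cocycles $Q_{\mu_l}(I+G_l)Q_{\mu_l}$, $j\le l\le J$, and nested intervals $T_l$. On $T_l$ we shall have $\|G_l\|_{N_l}\le C$ and $|\mu_l|\le CW(n)$, and $\nu_l=\wh G_l(0)_{21}$ will map $T_l$ onto $[-W(N_l),W(N_l)]$.

For $Q=Q_\mu$, the action of $\cL$ on the $m$-th mode is
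\begin{multline}\label{L}
\cL(\xi)(y_1\me+y_2\ms+y_3\mf)\\=\bigl(\nabla y_1+\mu\Sigma y_2-\tfrac{\mu^2}4\nabla y_3\bigr)\me+\bigl(\nabla y_2-\tfrac\mu2\Sigma y_3\bigr)\ms+\nabla y_3\mf ,
\end{multline}
where $\xi=m\omega$, $\nabla=2i\sin\pi\xi$, and $\Sigma=2\cos\pi\xi$. Hence
\[
|\cL(\xi)^{-1}|\le C\nt\xi^{-1}\bigl(1+|\mu|/\nt\xi\bigr)^2 .
\]
Since $|\mu_l|N_l\le CK$, \eqref{roth} and \eqref{sum} show that the sum of these norms over $0<|m|\le2N_l$ is at most $C_KN_l^{3/2}$. So Lemma \ref{l_step} removes the modes $0<|m|\le N_{l+1}$ of $G_l^\circ$ with an error $O_K(N_l^{-1/2})$.

Next put $h_l=\wh G_l(0)_{12}$ and $\mu_{l+1}=\mu_l+h_l$. Changing $\mu_l$ to $\mu_{l+1}$ multiplies the middle factor on both sides by $Q_{-h_l}$. This subtracts $h_l\me$, up to an error $O(|h_l|)$. The diagonal entries of $\wh G_l(0)$ are equal by reversibility, and hence small by \eqref{trace}. Altogether,
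\[
G_{l+1}=\nu_l\mf+\Pi_{>N_{l+1}}G_l+O_K(N_l^{-1/2})\quad\text{in}\quad\|\cdot\|_{N_{l+1}} .
\]
As in Lemma \ref{l_kam}, this gives $T_{l+1}$ and the bound on $G_{l+1}$. It also gives $\sum_{l>j}|h_l|=o(W(n))$, which bounds $\mu_{l+1}$.

Put $T=T_J$ and $\mu=\mu_J$. On $T$ we have $\nu_j=\nu_J+o(W(n))=o(W(n))$. So \eqref{zero} and \eqref{sign} yield
\begin{equation}\label{mu}
\mu=\Gamma_n+o(W(n)),\quad\lambda_0\mu>0,\quad|\mu|\asymp W(n),\quad NW(N)\le C|\mu|/K .
\end{equation}
Define $w_0$ by $\wh w_0(0)=\nu_J$ and $\wh w_0(m)=-\lambda_0\max(N,|m|)^{-2}$ for $m\ne0$. One more application of Lemma \ref{l_step} removes the modes $0<|m|\le N$ of $G_J^\circ-w_0\mf$. In view of \eqref{high}, we arrive at
\begin{equation}\label{pre}
Q_\mu(I+w_0\mf+G)Q_\mu,\qquad\|G\|_N\le C,\quad\|G_{21}\|_N\le C/K+o(1).
\end{equation}

\textbf{3.} \emph{A linear decomposition.} So far all functions are continuous and piecewise smooth, with corners only at $0$ and $\frac12$. Consider the norm $\|F\|_*=\|F\|_N+\eta\|F'\|_\infty$ on the functions in $\cR$ for which it is finite. Choose $\eta>0$ so small that $\|w_0\|_*+\|G\|_*\le C$ on $T$. Both $w_0$ and $G$ are continuous in $k$ in this norm. The product estimate \eqref{alg} holds for $\|\cdot\|_*$, with a constant independent of $\eta$.

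We claim that there are linear maps $G\mapsto Y$ and $G\mapsto g$, with $g$ scalar, such that
\begin{gather}
G^\circ=\cL Y+g\mf,\qquad|\mu|\,\|Y\|_*+\|g\|_*\le C_\eps\|G\|_*,\label{dec}\\
\|g\|_N\le\|G_{21}\|_N+C\eps\|G\|_N .\label{dec2}
\end{gather}
Let $g_1\me+g_2\ms+g_3\mf$ be a mode of $G^\circ$. Its first two components are matched in \eqref{L} by
\[
y_1=0,\qquad y_2=\frac{2\mu\Sigma g_1-\mu^2\nabla g_2}{\mu^2(2\Sigma^2-\nabla^2)},\qquad y_3=\frac{4(\nabla g_1-\mu\Sigma g_2)}{\mu^2(2\Sigma^2-\nabla^2)} ,
\]
where $2\Sigma^2-\nabla^2\ge4$. Denote this linear map by $\mathcal M_0(\xi)$. Let $\chi(\xi)$ equal $1$ for $\nt\xi\le\eps W(n)$, vanish for $\nt\xi\ge2\eps W(n)$, and be linear in between. Put
\[
\mathcal M=\chi\mathcal M_0+(1-\chi)\cL^{-1},\qquad\wh Y(m)=\mathcal M(m\omega)\wh{G^\circ}(m).
\]
Then the identity in \eqref{dec} holds with $\wh g(m)=\chi(m\omega)(g_3-\nabla y_3)$. On the support of $\chi$ we have $|\nabla|\le C\eps|\mu|$ and $|y_3|\le C|\wh G(m)|/|\mu|$. This proves \eqref{dec2}. The construction preserves reality and the parities.

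The symbol $\mathcal M$ is $2$-periodic and Lipschitz, and
\[
|\mathcal M(\xi)|\le C_\eps(|\mu|+\nt\xi)^{-1},\qquad|\mathcal M'(\xi)|\le C_\eps(|\mu|+\nt\xi)^{-2}.
\]
The sum of the norms of its Fourier coefficients is therefore at most
\[
C\bigl(\|\mathcal M\|_{L^2}+\|\mathcal M\|_{L^2}^{1/2}\|\mathcal M'\|_{L^2}^{1/2}\bigr)\le C_\eps/|\mu| .
\]
The symbol of $G\mapsto g$ is bounded, is supported where $\nt\xi\le C|\mu|$, and has derivative $O_\eps(1/|\mu|)$. For it the same sum is at most $C_\eps$. Thus both maps are absolutely convergent combinations of translations by multiples of $\omega/2$. Translations preserve $\|\cdot\|_*$, and \eqref{dec} follows. Both maps depend continuously on $\mu$.

\textbf{4.} \emph{Iteration at the scale $N$.} Conjugate \eqref{pre} by $e^Y$. By \eqref{alg}, \eqref{mu}, and \eqref{dec}, Lemma \ref{l_step} applies in $\|\cdot\|_*$ with $y\le C_\eps\|G\|_*/K$. Also $\tr G=w_0G_{12}-\det G$ has norm at most $C_\eps\|G\|_*/K$. The new cocycle is therefore
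\[
Q_\mu\bigl(I+(w_0+g)\mf+\widetilde G\bigr)Q_\mu,\qquad\|\widetilde G\|_*\le C_\eps\|G\|_*/K .
\]
For large $K$ this step can be repeated indefinitely. The remainders decrease geometrically, and the coefficients of $\mf$ stay bounded by $C_\eps$. The conjugations converge uniformly. In the limit we obtain $Q_\mu(I+w\mf)Q_\mu$, where $w\in\cR$ is real, even, and continuous in $k$. By \eqref{pre} and \eqref{dec2},
\[
\|w-w_0\|_N\le C\eps+C_\eps/K+o(1).
\]
Our choice of constants makes the right side so small that
\[
\tfrac12\le\wh w(m)/\wh w_0(m)\le\tfrac32\quad(m\ne0),\qquad|\wh w(0)-\nu_J|\le\tfrac12W(N).
\]
Since $\lambda_0\mu>0$, the functions $V_k=\mu w$ satisfy \eqref{V} with a common $b>0$.

\textbf{5.} \emph{The sign of $E_0$.} As $\nu_J$ attains $\pm W(N)$, the mean $\wh V_k(0)$ is negative for some $k\in T$ and is at least $|\mu|W(N)/2$ for another. In the first case $E_0\le\wh V_k(0)<0$, by testing with long constant sequences.

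In the second case write $V_k(x)-\wh V_k(0)=y(x+\omega)-y(x)$. Applying \eqref{sum} to dyadic blocks gives $\|y\|_\infty\le C|\mu|N^{5/4}W(N)$. Summation by parts yields
\[
\sum_l\bigl(V_k(l\omega)-\wh V_k(0)\bigr)|u(l)|^2\ge-2\|y\|_\infty\|u(\cdot+1)-u\|\,\|u\| ,
\]
so $E_0\ge\wh V_k(0)-\|y\|_\infty^2$. Finally, $\|y\|_\infty^2\le Cn^{-2}N^{1/2}|\mu|W(N)=o(1)|\mu|W(N)$. Hence $E_0>0$.
\end{proof}

\begin{corollary}\label{c_eig}
Under the assumptions of Proposition \ref{p_nf}, for $\theta=0$ and for almost every $\theta$ the operator $\rH_\theta$ has a localized eigenvalue $k^2$ with $k\in\cS_j(\rho)$.
\end{corollary}
\begin{proof}
Let $Z$ solve the recursion for $Q_\mu(I+\mu^{-1}V_k\mf)Q_\mu$, and let $u(l)$ be the first component of $Q_\mu Z(\theta+l\omega-\frac\omega2)$. The second component is then $(u(l)-u(l-1))/\mu$, and the recursion is equivalent to $\rh_\theta u=0$. Apply Theorem \ref{th_msa}. The conjugations and $P$ are bounded, so exponential decay passes to the solution of $\rH_\theta u=k^2u$.
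\end{proof}

\section{The spectrum of the operator $\rH_\theta$}\label{s5}

\subsection{Absolutely continuous spectrum}

Let $\mathcal D_{R,\vartheta}$ be the set of $\rho$ such that $R<\rho/\omega<2R$, $|\sin(\rho/\omega)|>\vartheta$, and
\begin{equation}\label{dio2}
\nt{\rho/\pi+m\omega}\ge2\max(N_0,|m|)^{-9/8},\qquad m\in\Z .
\end{equation}
Its points are admissible up to $\infty$, and $|\mathcal D_{R,\vartheta}|\ge\omega R(1-C\vartheta-o(1))$ with an absolute constant $C$.

\begin{lemma}\label{l_rot}
For large $R$ and $\rho\in\mathcal D_{R,\vartheta}$, the set $\bigcap_j\cS_j(\rho)$ consists of one point $k(\rho)$. The map $k(\cdot)$ is continuous, and its image has measure at least $R(1-C\vartheta-o(1))$.
\end{lemma}
\begin{proof}
The intersection is nonempty by compactness. Let $k$ and $k'$ lie in the intersections for $\rho$ and $\rho'$, with $|k-k'|\le R^{-1/2}$. By \eqref{A}, $A_k^{-1}\partial_kA_k=\omega\mj+o(1)$. So the map $B$ of Lemma \ref{l_kam}$(iii)$ for $(\rho,k)$ conjugates $A_{k'}$ to $e^{\rho\mj}\bigl(I+(k'-k)(\omega\mj+o(1))\bigr)$. Comparing rotation numbers, we get
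\[
\rho'-\rho=(\omega+o(1))(k'-k).
\]
This holds at first modulo $2\pi$, and then exactly because both sides are small. Since $|I(\rho)|=O(1/R)$, uniqueness and continuity follow. The inverse of $k(\cdot)$ is locally Lipschitz with constant $\omega+o(1)$, which gives the measure estimate.
\end{proof}

Let $\vartheta$ run through $\frac12,\frac13,\dots$, and let $R$ run through the powers of $2$ that are large enough, depending on $\vartheta$, for the arguments of this section. Let $\cK$ be the set of all numbers $k(\rho)^2$ so obtained, minus the null set of its points that have a neighborhood in which it is null.

\begin{theorem}\label{th_ac}
The set $\cK$ has density one in $\R_+$. For every $\theta$ we have $\cK\subset\sigma_{ac}(\rH_\theta)$, and the spectrum of $\rH_\theta$ is purely absolutely continuous on $\cK$.
\end{theorem}
\begin{proof}
The density follows from Lemma \ref{l_rot}, as $\vartheta$ is arbitrarily small. By Lemma \ref{l_kam}$(iii)$, the transfer matrices are bounded for $E\in\cK$. It remains to apply Lemma \ref{l_bdd}.
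\end{proof}

\subsection{Point spectrum}

\begin{theorem}\label{th_pp}
Let $\omega$ be of Roth type and $\alpha\beta_0\ne0$. There is a set $\Omega\ni0$ of full measure such that for $\theta\in\Omega$ the following hold.

$(i)$ If $\beta_1/\beta_0>1$, then every point of $\cK$ is a limit of localized eigenvalues of $\rH_\theta$. Thus $\cK\subset\sigma_{ac}(\rH_\theta)\cap\sigma_{pp}(\rH_\theta)$.

$(ii)$ If $\beta_1/\beta_0<1$, then for all odd $n>0$ outside a set of density zero, $\rH_\theta$ has a localized eigenvalue $k^2$ with $k=\pi n+2\pi/\omega+O(1/n)$.
\end{theorem}
\begin{proof}
Corollary \ref{c_eig} will be used for countably many choices of $(\vartheta,R,n,\rho)$. Let $\Omega$ be the intersection of the resulting sets of phases.

$(i)$ For odd $n\ge R^3$ we have $W(n)\asymp1/(Rn^2)$. By \eqref{asym} and \eqref{Gamma},
\[
\Gamma_n=\frac{\lambda_1-\lambda_0}{n^2}+O\Bigl(\frac R{n^3}\Bigr)=\frac{\alpha(\beta_1-\beta_0+o(1))}{2\pi^2kn^2}.
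\]
Since $\beta_0(\beta_1-\beta_0)>0$, condition \eqref{sign} holds with $c_2$ independent of $R$.

Fix $\rho\in\mathcal D_{R,\vartheta}$. For every large $L$ there are an odd $n\in[1,L]$ and $\rho_L\in\pi n\omega+2\pi\Z$ with $|\rho_L-\rho|\le L^{-49/50}$, by the density of the multiples of $\omega$. By \eqref{dio2}, $n\to\infty$ as $L\to\infty$. Let us check \eqref{dio} for $\rho_L$ and $|m|<n$. If $\max(N_0,|m|)^{-9/8}\ge L^{-49/50}$, it follows from \eqref{dio2}. Otherwise $|m|^{5/4}>L^{49/45}$ for large $L$, and
\[
\nt{\rho_L/\pi+m\omega}=\nt{(n+m)\omega}\ge cL^{-51/50}\ge|m|^{-5/4}.
\]

So Corollary \ref{c_eig} gives localized eigenvalues $k_L^2$ with $k_L\in\cS_{j(L)}(\rho_L)$ and $j(L)\to\infty$. Each $\tau_j$ is continuous in $(\rho,k)$. Hence every limit point of $k_L$ lies in all the sets $\cS_j(\rho)$. By Lemma \ref{l_rot}, $k_L\to k(\rho)$.

$(ii)$ Take $\vartheta=\frac12|\sin(2\pi/\omega)|>0$ and $\rho=\pi n\omega+2\pi$, with $n$ odd and $R<\rho/\omega<2R$. Then $R/4\le n\le R$ and $W(n)\asymp R^{-2}$. For fixed $m$ and $d>0$, at most $C_\eps dR^{1+\eps}$ of the integers $n\in(|m|,R]$ satisfy $\nt{(n+m)\omega}<d$. Hence the number of $n$ for which $\rho$ is not admissible up to $n$ is at most
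\[
C_\eps R^{1+\eps}\sum_m\max(N_0,|m|)^{-5/4}\le C_\eps R^{7/8+\eps}=o(R).
\]

The function $z(x)e^{i\kappa x}$ solves the equation with $\alpha=0$. Taking Fourier coefficients, we get
\[
\bigl(k^2-(\kappa-2\pi n)^2\bigr)\wh z(-n)=\beta_0z(0)-\beta_1z(\tfrac12).
\]
On $I(\rho)$, both $k$ and $\kappa$ equal $\pi n+2\pi/\omega+O(1/R)$. So the factor on the left is $8\pi^2n\omega^{-1}(1+o(1))$. Since $z=1+O(1/R)$, we have $z^2=2z-1+O(R^{-2})$, and \eqref{Gamma} gives
\[
\Gamma_n=\frac{\alpha\omega(\beta_0-\beta_1+o(1))}{4\pi^2kn}.
\]
Now $\beta_0(\beta_0-\beta_1)>0$, so \eqref{sign} holds. Corollary \ref{c_eig} completes the proof.
\end{proof}

\begin{corollary}
Let $\alpha\ne0$ and $(\beta_0,\beta_1)\ne(0,0)$. Then for almost every $\theta$ the operator $\rH_\theta$ has both absolutely continuous spectrum and localized eigenvalues in every half-line $(E,\infty)$.
\end{corollary}
\begin{proof}
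Translation by $\frac12$ interchanges $\beta_0$ and $\beta_1$, so we may assume that $\beta_0\ne0$. If $\beta_1=\beta_0$, the dilation $x\mapsto2x$ leads to the case $\beta_1=0$ with frequency $2\omega$, which is again of Roth type. Now apply Theorems \ref{th_ac} and \ref{th_pp}.
\end{proof}

\end{document}
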